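# Forced vibrations of a nonlinear string with an irrational period

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $T$-periodic solutions of $u_{tt}-u_{xx}+g(u)=f(x,t)$ on $(0,\pi)$, with Dirichlet conditions, when $T/\pi$ is irrational and $f$ need not be small. By averaging the nonlinear term over the nearly resonant eigenspaces, we obtain two results valid for almost every $T$. For a generic continuous $f$ there is no bounded solution, whatever $g\in C^2$ is, and no weak solution at all if $g$ is a polynomial of degree at least two. On the other hand, for $g(u)=\pm u^3$, every Hölder continuous $f$ admits infinitely many continuous solutions.

## 1. Introduction

The forced vibrations of a string with fixed ends are described by
$$
\begin{cases}u_{tt}-u_{xx}+g(u)=f(x,t), & 0<x<\pi,\ t\in\mathbb R,\\ u(0,t)=u(\pi,t)=0,\qquad u(x,t+T)=u(x,t),\end{cases}\tag{1.1}
$$
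where $f$ is $T$-periodic in $t$. Whether (1.1) has a solution for a given $f$ is Question 1 in the survey of Brezis [3]. With $\omega:=2\pi/T$, the eigenvalues of the linear part are, up to sign,
$$\lambda(k):=\omega^2l^2-j^2,\qquad k=(j,l)\in\mathbb Z^2,\ j\ne0.$$

If $T/\pi$ is rational, the eigenvalues are isolated and there is a global theory. Brezis and Nirenberg [4] solved (1.1) for monotone $g$ under a condition of Landesman–Lazer type. Tanaka [15] found infinitely many solutions for $g(u)=\pm|u|^{p-1}u$, $p>1$, and every $f\in L^{(p+1)/p}$.

For almost every $T$, however, the eigenvalues are dense in $\mathbb R$. The known results for irrational $T/\pi$ concern a null set of periods for which the spectrum has gaps [12], perturbative regimes [1], [8], [13], or regularizing nonlinearities [6]. As far as we know, for a typical period it has remained open whether $u_{tt}-u_{xx}+u^3=f$ is solvable for every continuous $f$, and even for every smooth $f$. We show that the first answer is negative and the second is positive.

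Our approach has a parallel in the treatment of parabolic problems at resonance by Kokocki [11]. There the equation is projected onto the kernel of its linear part, the nonlinear term is replaced by its average restricted to that kernel, and a sign condition on the averaged map produces a periodic solution. In (1.1) the role of the kernel is taken by the infinitely many eigenspaces with $\lambda(k)$ close to $\mu$, the mean value of $g'(u)$. When the eigenvalues are dense, every solution is at resonance in this sense.

In Sections 2 and 3 we use translations along characteristics to prove that, for suitably separated frequencies $a_1,\dots,a_n$ with eigenvalues in a given interval,
$$\sum_{i=1}^n\big|\widehat{g(u)}(a_i)-\mu\,\widehat u(a_i)\big|\le Cn^{1/2-1/p}.$$
Cauchy–Schwarz would give at best $Cn^{1/2}$. The gain imposes a necessary condition on $f$, which a generic continuous function violates (Theorem 3.2).

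In Section 4 we take a cubic $g$ and fix a large $\mu$ in advance. On the eigenspace of a frequency $a$ the averaged map is
$$v\mapsto\big(\mu-\lambda(a)-\tfrac34\|v\|_2^2\big)v.$$
Its sign on the boundary of an annulus lets us excite that eigenspace. We excite infinitely many of them, until the mean of $g'(u)$ is exactly $\mu$. This solves (1.1) for forces of any size with only logarithmic regularity (Theorem 4.1). Section 5 verifies the arithmetic hypotheses. Our existence theorem leaves out a null set of periods, and we do not claim that its solutions are classical.

Several other ideas are borrowed. Subtracting the mean of $g'(u)$ is the Wick ordering used by Bourgain [2]. The Riesz product in Section 3 is due to Salem and Zygmund (see [16]). The use of a generic parameter in Lemma 4.6 is a form of Struwe's monotonicity trick, and the successive excitation of distant modes is modelled on multibump constructions. Free vibrations with a strongly excited higher mode were constructed, for a rational frequency, in [7].

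*Notation and terminology.* We rescale the period to $2\pi$ and extend $u$ and $f$ oddly in $x$ to $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$, with points $y=(x,t)$. The mean of $h$ is $\langle h\rangle$, and norms refer to the normalized measure. We put $\chi_k(y)=e^{\mathrm ik\cdot y}$, $\widehat h(k)=\langle h\chi_{-k}\rangle$ and $A=\partial_x^2-\omega^2\partial_t^2$, so that $A\chi_k=\lambda(k)\chi_k$.

Let $\tilde g(x,s)=g(s)$ for $0<x<\pi$, $\tilde g(x,s)=-g(-s)$ for $-\pi<x<0$, and $F(u)(y)=\tilde g(x,u(y))$. A *weak solution* is a real function $u$, odd in $x$, such that $u,F(u)\in L^1$ and
$$Au=F(u)-f\tag{1.2}$$
in the sense of distributions on $\mathbb T^2$.

Throughout, $\mathbb N=\{1,2,\dots\}$ and $\omega=[c_0;c_1,c_2,\dots]$ is irrational, with convergents $p_n/q_n$. Constants may depend on $\omega$. We recall from [10] that $q_{n+2}\ge2q_n$, $q_{n+1}\le(c_{n+1}+1)q_n$, $|\omega q_n-p_n|<1/q_{n+1}$, and
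$$|\omega l-j|\ge\frac1{2q_m}\qquad\text{for } (j,l)\ne0,\ |l|<q_m,\ m\ge1.\tag{1.3}$$

## 2. Translation along characteristics operator

For $a=(j,l)\in\mathbb N^2$ consider the characteristic vectors
$$\tau_a=\frac\pi\omega(\omega l-j)(1,\omega),\qquad \tau_a'=\frac\pi\omega(\omega l+j)(-1,\omega).$$
Since $\tau_a-\tau_a'=2\pi(l,-j)$, they define the same translation $\Phi_ah:=h(\cdot+\tau_a)$ on $\mathbb T^2$. With $\Delta_a:=\Phi_a-I$ we have
$$\widehat{\Delta_ah}(a)=\big(e^{\mathrm i\pi\lambda(a)/\omega}-1\big)\widehat h(a).\tag{2.1}$$
If $|a|\to\infty$ while $\lambda(a)$ stays bounded, then $\tau_a\to0$.

Fix a real, smooth, radial function $\vartheta$ on $\mathbb R^2$, equal to $1$ for $|k|\le1$ and to $0$ for $|k|\ge2$. Let $E_L$ be the Fourier multiplier $\vartheta(k/L)$. For $R\ge2$ put
$$\mathcal B_R=\{(u,p)\ :\ 2\le p\le R,\ \|u\|_p\le R,\ \|Au\|_1\le R\}.$$
The next theorem says that $\Phi_a$ moves only one band of frequencies of such a function $u$.

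**Theorem 2.1.** *Let $J$ be a bounded interval, $R\ge2$, $L\ge1$ and $\eta>0$. For all but finitely many $a\in\mathbb N^2$ with $\lambda(a)\in J$, and for all $L'$ large enough depending on $a$, the operator $\Pi=E_{L'}-E_L$ has the following properties for every $(u,p)\in\mathcal B_R$:*

(a) $\|\Delta_a(u-\Pi u)\|_p\le\eta$;

(b) *the function $h=\chi_{-a}\Delta_au$ satisfies $\|h-\langle h\rangle-\Pi h\|_p\le\eta$.*

High frequencies will be handled by the following lemma.

**Lemma 2.2.** *There is $H_a\in L^\infty(\mathbb T^2)$ such that $\Delta_a^2u=H_a*Au$ whenever $u,Au\in L^1$. Moreover,*
$$\|\Delta_ah\|_p\le\frac2r\|h\|_p+r\|\Delta_a^2h\|_p\qquad\text{for } h\in L^p,\ r\in\mathbb N.$$

*Proof.* For smooth $u$,
$$\Delta_a^2u(y)=\int_0^1\!\!\int_0^1(\tau_a\cdot\nabla)(\tau_a'\cdot\nabla)u(y+s\tau_a+s'\tau_a')\,ds\,ds'.$$
The differential operator here is a multiple of $A$. The integral is taken over a nondegenerate parallelogram, which covers the torus a bounded number of times. This gives $H_a$, and the general case follows by mollification. The inequality follows from
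$$r\Delta_a=\Phi_a^r-I-\sum_{0\le i<r}(\Phi_a^i-I)\Delta_a.\qquad\square$$

*Proof of Theorem 2.1.* Let $|a|\to\infty$ with $\lambda(a)\in J$. Then $\|\Delta_aE_Lu\|_p\le C_LR|\tau_a|\to0$. For a fixed $k=(j',l')\neq0$, one linear factor of $\lambda(a+k)$ tends to infinity and the other to $\omega l'-j'\ne0$. Hence
$$|\widehat h(k)|\le2|\widehat u(a+k)|\le 2R/|\lambda(a+k)|\to0.$$
So for all but finitely many $a$, both $\|\Delta_aE_Lu\|_p$ and $\|E_Lh-\langle h\rangle\|_p$ are at most $\eta/2$ on $\mathcal B_R$.

Fix such an $a$, and let $M$ be either $I-E_{L'}$ or $\chi_a(I-E_{L'})\chi_{-a}$. These are Fourier multipliers, bounded on every $L^p$ by a constant independent of $L'$, and $\|MH_a\|_R\to0$ as $L'\to\infty$. By Lemma 2.2,
$$\|\Delta_aMu\|_p\le CR/r+rR\|MH_a\|_R.$$
Choose $r$, and then $L'$, so that the right side is at most $\eta/2$. The first choice of $M$ gives (a) and the second gives (b). $\square$

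We also need the Littlewood–Paley inequality in the following form. It follows from the Mikhlin multiplier theorem, transference and Khinchin's inequality (see [9]).

**Proposition 2.3.** *If $L_{i+1}\ge4L_i$ and $\Pi_i=E_{L_{i+1}}-E_{L_i}$, then*
$$\Big\|\Big(\sum_i|\Pi_ih|^2\Big)^{1/2}\Big\|_r\le C\|h\|_r,\qquad 1<r<\infty.$$
*The constant does not depend on $(L_i)$ and is locally bounded in $r$.*

## 3. Averaging principle on nearly resonant eigenspaces

In this section $g\in C^2(\mathbb R)$, and we use the bound
$$|g(0)|+|g'(0)|\le R,\qquad |g''(s)|\le R(1+|s|)^{p-2}.\tag{3.1}$$
For real $u\in L^p$ put $W=\partial_s\tilde g(x,u)$ and $\mu=\langle W\rangle$.

**Theorem 3.1.** *Let $R\ge2$. Let $J$ be a compact interval, disjoint from $2\omega\mathbb Z$, which contains $\lambda(a)$ for infinitely many $a\in\mathbb N^2$. There is $C=C(R,J)$ such that for every $n$ one can find $a_i=(j_i,l_i)\in\mathbb N^2$, $1\le i\le n$, with $\lambda(a_i)\in J$ and*
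$$\sum_{i=1}^n\big|\widehat{F(u)}(a_i)-\mu\,\widehat u(a_i)\big|\le Cn^{1/2-1/p}\tag{3.2}$$
*for all real $u$ with $(u,p)\in\mathcal B_R$ and all $g$ satisfying (3.1). One may take $l_1$ arbitrarily large and $l_{i+1}\ge3l_i$.*

*Proof.* Put $\eta=n^{-2}$ and $L_1=1$. Given $L_i$, choose $a_i$ and $L_{i+1}\ge4L_i$ by Theorem 2.1, with $l_i$ as large as required and $|\tau_{a_i}|\le1/n$. We abbreviate the subscript $a_i$ to $i$, and put $U_i=\Pi_iu$, $D_i=\Delta_iu$.

We have $\|W\|_{p'}\le C$, where $p'=p/(p-1)\le2$. Proposition 2.3, with the Hölder and Minkowski inequalities, gives
$$\sum_i\|U_i\|_p^p\le C,\qquad\sum_i\big\langle(1+|u|)^{p-2}U_i^2\big\rangle\le C,\qquad\sum_i\|\Pi_iW\|_{p'}^2\le C.\tag{3.3}$$
By Theorem 2.1 (a),
$$\|D_i-\Phi_iU_i+U_i\|_p\le\eta,\qquad\text{and so}\qquad\sum_i\|D_i\|_p^p\le C.\tag{3.4}$$
We claim that
$$\Delta_iF(u)=WD_i+r_i,\qquad\text{where}\quad\sum_i\|r_i\|_1\le C.\tag{3.5}$$

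We first deal with the jumps of $\tilde g$ in $x$. Let $\sigma_i\ne0$ be the first coordinate of $\tau_i$, and let $\Omega_i=\{y:\operatorname{dist}(x,\pi\mathbb Z)\le|\sigma_i|\}$. The sets $\Omega_i+3s\tau_i$, $s=0,\dots,n-1$, are disjoint. On one of them the $L^p$ norm of $Z_i=u-U_i$ is therefore at most $Cn^{-1/p}$. Since $\|\Delta_iZ_i\|_p\le\eta$,
$$\|Z_i\|_{L^p(\Omega_i)}\le Cn^{-1/p}+3n\eta\le Cn^{-1/p}.$$
Together with (3.3) this yields $\sum_i\int_{\Omega_i}(1+|u|)^p\le C$. As $\tilde g(x+\sigma_i,\cdot)=\tilde g(x,\cdot)$ unless $y+\tau_i\in\Omega_i$, we obtain
$$\sum_i\|\Phi_iF(u)-F(\Phi_iu)\|_1\le C.$$

Next, by Taylor's formula,
$$|F(\Phi_iu)-F(u)-WD_i|\le C(1+|u|)^{p-2}D_i^2+C|D_i|^p.$$
In view of (3.3) and (3.4), it remains to bound $\sum_i\langle(1+|u|)^{p-2}(\Phi_iU_i)^2\rangle$. Since $|u|\le|\Phi_iu|+|D_i|$, its $i$-th term is at most
$$C\big\langle(1+|u|)^{p-2}U_i^2\big\rangle+C\|D_i\|_p^p+C\|U_i\|_p^p.$$
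This proves (3.5).

Now take the Fourier coefficient of (3.5) at $a_i$ and use (2.1). With $h_i=\chi_{-a_i}D_i$,
$$\big(e^{\mathrm i\pi\lambda(a_i)/\omega}-1\big)\big(\widehat{F(u)}(a_i)-\mu\widehat u(a_i)\big)=\big\langle W(h_i-\langle h_i\rangle)\big\rangle+\widehat{r_i}(a_i).$$
The first factor is bounded away from zero for $\lambda(a_i)\in J$. By Theorem 2.1 (b), the modulus of the right side is at most
$$\|\Pi_iW\|_{p'}\|D_i\|_p+C\eta+\|r_i\|_1.$$
Summing over $i$, and using (3.3)–(3.5) and Hölder's inequality, we get (3.2). $\square$

Let $C_T$ be the Banach space of continuous functions on $[0,\pi]\times\mathbb R$ that are $T$-periodic in $t$. We apply Theorem 3.1 under the assumption

**(A1)** the set $\{\lambda(a):a\in\mathbb N^2\}$ is dense in $\mathbb R$.

**Theorem 3.2.** *If (A1) holds, there is a residual set $\mathcal R\subset C_T$ such that, for every $f\in\mathcal R$ and every $g\in C^2(\mathbb R)$:*

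(a) *problem (1.1) has no bounded weak solution;*

(b) *if $|g''(s)|\le C(1+|s|)^{p-2}$ for some $p\ge2$, then (1.1) has no weak solution in $L^p$.*

*Proof.* Part (a) follows from (b) with $p=2$, after changing $g$ outside the range of the solution.

Let $\mathcal F_R$ be the set of $f\in C_T$ for which (1.2) holds with some $(u,p)\in\mathcal B_R$ and some $g$ satisfying (3.1). It suffices to show that $\mathcal F_R$ is nowhere dense for each integer $R\ge2$. For all these $u$ and $g$ we have $|\mu|\le M$, where $M$ depends only on $R$.

Let $\delta>0$, and let $f_0\in C_T$ be a trigonometric polynomial in $t$ with coefficients continuous in $x$. Such functions are dense. Take $\nu\in\mathbb N$ with $\delta\sqrt\nu>12MR$, and divide $[-M,M]$ into $\nu$ equal parts. In the $s$-th part choose a compact interval of positive length disjoint from $2\omega\mathbb Z$. Let $B_s$ be a set of $n$ frequencies given by Theorem 3.1 for this interval. We arrange that the second coordinates of all $n\nu$ frequencies exceed the degree of $f_0$ and increase with ratios at least $3$.

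Let $f\in\mathcal F_R$, and suppose that $\mu$ lies in the $s$-th part. By (1.2),
$$\widehat f(a)=(\mu-\lambda(a))\widehat u(a)+\big(\widehat{F(u)}(a)-\mu\widehat u(a)\big).$$
Hence Bessel's inequality and (3.2) give
$$\min_s\sum_{a\in B_s}|\widehat f(a)|\le\frac{2MR}{\nu}\sqrt n+C_\nu n^{1/2-1/R}\le\frac{3MR}\nu\sqrt n,\tag{3.6}$$
provided $n$ was chosen large enough. The bound (3.6) persists on the closure of $\mathcal F_R$.

Put $\beta=(n\nu)^{-1/2}$ and
$$h=\operatorname{Im}\prod_{(j,l)\in B_1\cup\dots\cup B_\nu}(1+\mathrm i\beta\sin jx\cos lt).$$
Then $|h|\le(1+\beta^2)^{n\nu/2}\le2$. The combinations of the numbers $l$ with coefficients $0,\pm1$ are all distinct, so $|\widehat h(a)|=\beta/4$ for each chosen $a$. For $f=f_0+\delta h$ the left side of (3.6) is thus $\frac\delta4\sqrt{n/\nu}$, which exceeds the right side. So $f_0+\delta h$ lies outside the closure of $\mathcal F_R$. $\square$

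## 4. Periodic problems with a cubic nonlinearity

We now assume that

**(A2)** for every bounded interval $J$,
$$\lim_{L\to\infty}\frac{\#\{(j,l)\in\mathbb N^2: l\le L,\ \lambda(j,l)\in J\}}{\log L}=\frac{|J|}{2\omega};$$

**(A3)** $\sum_{n=1}^mc_n^{3/4}\le Cm$ for all $m\ge1$.

**Theorem 4.1.** *Assume (A2) and (A3). Let $g(u)=\alpha u+\gamma u^3$ with $\alpha\in\mathbb R$ and $\gamma\ne0$, and let*
$$\sum_{k=(j,l)}\log^{100}(2+|l|)\,|\widehat f(k)|^2<\infty.\tag{4.1}$$
*Then (1.1) has weak solutions with absolutely convergent Fourier series and arbitrarily large $L^2$ norm.*

By scaling we may take $\gamma=\pm1$. If $\gamma=-1$, we change the signs of $A$, $\lambda$, $\alpha$ and $f$; nothing below is affected by the sign of the form $\lambda$. The problem then becomes the system
$$(A-\mu)u=N(u)-f,\qquad N(u):=u^3-3\langle u^2\rangle u,\tag{4.2}$$
$$\mu=\alpha+3\langle u^2\rangle.\tag{4.3}$$
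We shall construct many solutions of (4.2) for one value of $\mu$, and obtain (4.3) in a limit.

All functions in this section are real and odd in $x$, so a *frequency* is a vector $k=(j,l)\in\mathbb Z^2$ with $j\ne0$. We divide the frequencies into the shells
$$S_0=\{|l|<q_1\},\qquad S_n=\{q_n\le|l|<q_{n+1}\}\quad(n\ge1).$$
Write $n(k)=n$ for $k\in S_n$, and put $b_n=\sqrt{c_{n+1}}$. By (A3), $b_n\le C(1+n)^{2/3}$. Four frequencies form an *unpaired quadruple* if their sum is zero and no two of them are opposite.

**Lemma 4.2.** *Let $K\ge1$ and $\Lambda\ge2$.*

(a) *The shell $S_n$ contains at most $Cb_nK\log(2K)$ frequencies with $|\lambda(k)|\le K$.*

(b) *If an unpaired quadruple satisfies $|\lambda(k_i)|\le K$ for all $i$, then the numbers $n(k_i)$ differ by at most $12\log_2K+C$.*

(c) *There is $\kappa_0=\kappa_0(\Lambda)\in(0,1)$ such that, for $\mu\in[\Lambda,2\Lambda]$, every unpaired quadruple with $|\lambda(k_i)-\mu|\le\kappa_0$ for all $i$ lies on one line through the origin.*

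*Proof.* (a) The case $n=0$ is clear. Let $n\ge1$ and, by symmetry, $j,l>0$. Then $|\omega l-j|\le K/(\omega l)$, so the integer $d=jq_n-lp_n$ satisfies
$$|d|\le\frac{Kq_n}{\omega l}+\frac l{q_{n+1}}.$$
If $d=0$, then $k=i(p_n,q_n)$, and $|\lambda(k)|\ge i^2/(Cb_n^2)$ by (1.3). This gives at most $Cb_n\sqrt K$ frequencies.

In general $d$ determines $l$ modulo $q_n$, and $(d,l)$ determines $j$. If $|d|=1$, the inequality implies $\min(l,q_{n+1}-l)\le2Kq_n/\omega$, which leaves $CK$ frequencies. If $|d|\ge2$, it implies $q_n\le l\le2Kq_n/(\omega|d|)$. This leaves at most $2K/(\omega|d|)$ frequencies, and none if $|d|>2K/\omega$. Summing over $d$ proves (a).

(b) Let $D>0$ be the largest difference. There are $n<n'$ with $n'-n\ge D/3$ such that each $n(k_i)$ is at most $n$ or at least $n'$, and both cases occur. The sum $\ell$ of the frequencies of the first kind is nonzero, and $|\ell|\le CKq_{n+1}$.

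Group the other frequencies according to the sign of $jl$. Their two sums $(j^\pm,l^\pm)$ add up to $-\ell$ and satisfy
$$|\omega l^\pm\mp j^\pm|\le\frac{3K}{\omega q_{n'}}.$$
These relations imply $|l^\pm|<C_1Kq_{n+1}$, where we may take $C_1>1+6/\omega$. With $r=\lceil\log_2(C_1K)\rceil$ we get $|l^\pm|<q_{n+1+2r}$. One of the two sums is nonzero, so (1.3) gives
$$q_{n'}\le6Kq_{n+1+2r}/\omega<q_{n+1+4r}.$$
Thus $n'-n\le4r$.

(c) Let $B$ be the symmetric bilinear form of $\lambda$. For $i=1,2,3$ put $\ell_i=k_0+k_i\ne0$ and $\lambda_i=\lambda(\ell_i)$. Then
$$\lambda_1+\lambda_2+\lambda_3=\sum_{i=0}^3\lambda(k_i),\qquad2B(\ell_2,\ell_3)=\lambda(k_0)+\lambda(k_1)-\lambda(k_2)-\lambda(k_3),$$
and similarly for the other pairs. Hence $|B(\ell_i,\ell_{i'})|\le2\kappa_0$ for $i\ne i'$.

Let $d_1=\det(\ell_2,\ell_3)$ and define $d_2,d_3$ cyclically, so that $\sum d_i\ell_i=0$. If all $d_i$ vanish, then the $\ell_i$, and hence the $k_i$, lie on one line. Otherwise we may assume that $|d_1|=\max|d_i|\ge1$. Applying $B(\cdot,\ell_i)$ to the linear relation gives
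$$|d_i\lambda_i|\le4\kappa_0|d_1|,\qquad i=1,2,3.$$
In particular $|\lambda_1|\le4\kappa_0$. So for small $\kappa_0$,
$$|\lambda_2+\lambda_3|\le9\Lambda,\qquad\lambda_2\lambda_3=B(\ell_2,\ell_3)^2-\omega^2d_1^2\le-\omega^2d_1^2/2.$$
It follows that $|\lambda_2|,|\lambda_3|\ge c|d_1|$ with $c=c(\Lambda)>0$. If $4\kappa_0<c$, the integers $d_2,d_3$ vanish. Then $\ell_1=0$, a contradiction. $\square$

Given $\mu_*\in[\Lambda,2\Lambda]$, put $w_k=1+|\lambda(k)-\mu_*|$ and
$$|u|_n=\sum_{k\in S_n}w_k^{1/3}|\widehat u(k)|,\qquad|u|_n'=\sum_{k\in S_n}w_k^{-2/3}|\widehat u(k)|.$$
Since $w_k\to\infty$ within each shell, sets bounded in $|\cdot|_n$ are relatively compact in $\ell^1(S_n)$. Let $\mathcal W$ be the space of functions with absolutely convergent Fourier series. The symmetric trilinear map associated with $N$ is
$$N(u_1,u_2,u_3)=u_1u_2u_3-\langle u_1u_2\rangle u_3-\langle u_1u_3\rangle u_2-\langle u_2u_3\rangle u_1.$$
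We call a positive sequence $(x_n)$ *slowly varying* if $x_{n'}\le x_n(1+|n-n'|)^{48}$ for all $n,n'$.

**Lemma 4.3.** (a) *If $u_i\in\mathcal W$ and $|u_i|_n\le x^i_n$, where $x^1,x^2,x^3$ are slowly varying, then*
$$|N(u_1,u_2,u_3)|'_n\le\Gamma x_n^1x_n^2x_n^3,\qquad\Gamma:=C(\log\Lambda)^{148}.$$

(b) *If $u_i,u\in\mathcal W$, $\sup_{i,n}|u_i|_n<\infty$ and $u_i\to u$ coefficientwise, then $N(u_i)\to N(u)$ coefficientwise.*

*Proof.* The coefficient of $N(u_1,u_2,u_3)$ at $k$ is
$$\sum_{k_1+k_2+k_3=k}\big(1-\#\{i:k_i=k\}\big)\,\widehat{u_1}(k_1)\widehat{u_2}(k_2)\widehat{u_3}(k_3).\tag{4.4}$$
The bracket is $1$ if $(-k,k_1,k_2,k_3)$ is unpaired, $-1$ if $(k_1,k_2,k_3)$ is a permutation of $(k,k,-k)$, and $0$ otherwise.

For a nonzero term, let $D$ be the largest difference of the four shell indices and $w$ the largest of the four weights. Lemma 4.2 (b), with $K=3\Lambda w$, gives
$$w^{-1/3}\le\min(1,C\Lambda^{1/3}2^{-D/36}).$$
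Hence (a) holds with the constant
$$C\sum_{D\ge0}(1+D)^{147}\min(1,C\Lambda^{1/3}2^{-D/36})\le C(\log\Lambda)^{148}.$$
In (b), fix $k$. The terms with $w\ge K$ contribute at most $C_{k,\Lambda}\sum_D(1+D)^3\min(K^{-1/3},2^{-D/36})$, uniformly in $i$, and this tends to $0$ as $K\to\infty$. Only finitely many terms have $w<K$. $\square$

From now on $\Lambda$ is large, and
$$\varepsilon=\Lambda^{-1/24},\qquad e_n^0=\varepsilon(1+n)^{-16}.$$
In particular $\Gamma\varepsilon^{1/8}$ is as small as we wish. A number is *dyadic* if it is a negative integer power of $2$.

**Lemma 4.4.** *There are $\mu_*\in[\Lambda,2\Lambda]$, $\kappa\in(0,\kappa_0/2]$ and a set $G\subset[\mu_*-\kappa,\mu_*+\kappa]$ of positive measure with the following properties, in which $k$ is called singular if $|\lambda(k)-\mu_*|\le2\kappa$.*

(i) $|f|'_n\le(e^0_n)^3$ *for all $n$.*

(ii) $|\lambda(k)-\mu|\ge(e^0_{n(k)})^{1/8}$ *for all $k$ and all $\mu\in G$.*

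(iii) *For each $\mu\in G$ and each sufficiently small dyadic $\rho$, there are infinitely many $a\in\mathbb N^2$ such that $\pm a$ are the only singular frequencies on $\mathbb Ra$, and*
$$\rho^2\le\mu-\lambda(a)\le3\rho^2,\qquad|\lambda(k)-\mu|\ge\frac{\rho^{5/2}}{(1+|n(k)-n(a)|)^{2}}\quad\text{for all }k.\tag{4.5}$$

*Proof.* The mean of $w_k^{-2/3}$ over $\mu_*\in[\Lambda,2\Lambda]$ is at most $C(\Lambda+|\lambda(k)|)^{-2/3}$. By Lemma 4.2 (a) and (4.1),
$$\sum_{k\in S_n}(\Lambda+|\lambda(k)|)^{-4/3}\le Cb_n\Lambda^{-1/3}\log\Lambda,\qquad\sum_{k\in S_n}|\widehat f(k)|^2\le C(1+n)^{-100}.$$
So the mean of $\sum_n(1+n)^{48}|f|'_n$ is at most $C\Lambda^{-1/6}\sqrt{\log\Lambda}=o(\varepsilon^3)$. Also, the set of $\mu\in[\Lambda,2\Lambda]$ violating (ii) has measure at most
$$C\varepsilon^{1/8}\Lambda\log\Lambda\sum_nb_n(1+n)^{-2}=o(\Lambda).$$
Thus (ii), and (i) with $\mu_*=\mu$, hold on a set $G_0\subset[\Lambda,2\Lambda]$ of measure at least $3\Lambda/4$.

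Put $\beta_n=\sum_{n'}b_{n'}(1+|n-n'|)^{-2}$. Jensen's inequality and (A3) give $\sum_{n\le m}\beta_n^{3/2}\le Cm$. Given $M$, call $a\in\mathbb N^2$ *tame* if $\beta_{n(a)}\le M$. By Lemma 4.2 (a), at most $C_\Lambda mM^{-1/2}$ frequencies $a$ with $n(a)\le m$ and $|\lambda(a)|\le3\Lambda$ are not tame.

Let $X$ be the closed set of those $\mu\in[\Lambda,2\Lambda]$ every neighbourhood of which contains $\lambda(a)$ for infinitely many tame $a$. Apply (A2), with $L=q_{m+1}-1$, to finite unions of compact intervals in $[\Lambda,2\Lambda]\setminus X$. As $q_{m+1}\ge2^{m/2}$, we find that $[\Lambda,2\Lambda]\setminus X$ has measure at most $C_\Lambda M^{-1/2}$. Fix $M$ so that $|X|\ge\Lambda/2$.

For a dyadic $\rho$, divide $\mathbb R$ into intervals $[s,s+\rho^2)$, and keep those for which $(s-2\rho^2,s-\rho^2)$ meets $X$. For each interval kept, choose distinct tame $a_1,a_2,\dots$ with $\lambda(a_i)\in(s-2\rho^2,s-\rho^2)$. The first condition in (4.5) then holds on all of $[s,s+\rho^2)$. For each $i$, the second fails on a subset of measure at most $C_\Lambda M\rho^{5/2}$. By Fatou's lemma, the same bound holds for the set on which it fails for all large $i$.

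At most $C\Lambda\rho^{-2}$ intervals are kept, so these exceptional sets have total measure at most $C_\Lambda M\rho^{1/2}$. This is summable over dyadic $\rho$. A density point of $X$ lies in a kept interval for every small $\rho$. By the Borel–Cantelli lemma, there is a set $G_1$ of full measure in $X$ such that, for $\mu\in G_1$ and all small dyadic $\rho$, infinitely many tame $a$ satisfy (4.5).

Finally, write such an $a$ as $ra'$, with $a'$ primitive. The multiples $ia'$, $r/2\le i\le r$, lie in the shell of $a$ or in the two preceding ones. So Lemma 4.2 (a) gives $r\le r_0:=C_\Lambda M$. For $|i|\ne r$ we have
$$|\lambda(ia')-\lambda(a)|\ge\lambda(a)/r^2\ge r_0^{-2}.$$
It remains to take $\kappa\le\kappa_0/2$ with $4\kappa<r_0^{-2}$, a density point $\mu_*\in G_0\cap G_1$, and $G=G_0\cap G_1\cap[\mu_*-\kappa,\mu_*+\kappa]$. $\square$

A *configuration* $\mathcal K$ is a finite set of singular $a\in\mathbb N^2$, lying in distinct shells, together with dyadic numbers $\rho_a\le\rho_0:=\min(\varepsilon,\kappa^8)$. We require that $\pm a$ be the only singular frequencies on $\mathbb Ra$, and that the sequence
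$$e_n:=\max\Big(e_n^0,\ \max_{a\in\mathcal K}\rho_a(1+|n-n(a)|)^{-16}\Big)$$
satisfy $e_{n(a)}=\rho_a$ and $e^0_{n(a)}\le\rho_a^2$ for $a\in\mathcal K$. There are countably many configurations. Let $G(\mathcal K)$ be the set of $\mu\in G$ that satisfy (4.5) for each pair $(a,\rho_a)$.

For $a=(j,l)$, let $V_a$ be the span of $\sin jx\cos lt$ and $\sin jx\sin lt$. Let $P$ be the orthogonal projection onto $V=\bigoplus_{a\in\mathcal K}V_a$, and $Q=I-P$. Put
$$\mathcal D=\{v\in V:\|v_a\|_2\le3\rho_a\text{ for all }a\},\qquad\mathcal A=\{v\in\mathcal D:\|v_a\|_2\ge\rho_a\text{ for all }a\}.$$
Write $z=z^s+z^r$ for the splitting into singular and remaining frequencies. Let $Y$ be the Banach space of functions $z=Qz$ with finite norm
$$\|z\|_Y=\sup_n\big(e_n^{-2}|z^s|_n+e_n^{-11/4}|z^r|_n\big).$$

**Lemma 4.5.** *For $\mu\in G(\mathcal K)$ and $v\in\mathcal D$ there is exactly one $u=u(\mu,v)=v+z$ with $\|z\|_Y\le1$ such that*
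$$\Theta(\mu,v):=(\mu-A)u+N(u)-f\in V.$$
*The map $(\mu,v)\mapsto u\in\mathcal W$ is Lipschitz, $|u|_n\le13e_n$, and the components of $\Theta$ satisfy*
$$\big\|\Theta_a-\big(\mu-\lambda(a)-\tfrac34\|v_a\|_2^2\big)v_a\big\|_2\le\rho_a^3/8.\tag{4.6}$$

*Proof.* We look for a fixed point of $\Psi(z)=(A-\mu)^{-1}Q(N(v+z)-f)$. For $k\in S_n$,
$$\frac{w_k}{|\lambda(k)-\mu|}\le\begin{cases}3e_n^{-5/2}&\text{if $k$ is singular},\\3e_n^{-1/8}&\text{otherwise}.\end{cases}\tag{4.7}$$
Indeed, if $e_n=e_n^0$, this follows from Lemma 4.4 (ii). Otherwise $e_n\le\kappa^8$, and we use (4.5) in the first case and $|\lambda(k)-\mu|\ge\kappa$ in the second. Parts (i) and (ii) of that lemma also give $|(A-\mu)^{-1}f|_n\le3e_n^{23/8}$.

Consider a nonzero term of (4.4) in which all four frequencies are singular and $k_1$ is a frequency of $V$. By Lemma 4.2 (c) they lie on one line, so each of them is $\pm k_1$. The four Fourier coefficients of $v_a$ have modulus $\|v_a\|_2/2$. Therefore
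$$N(v,\tilde v,z^s)^s=0,\qquad N(v)^s=-\tfrac34\sum_{a\in\mathcal K}\|v_a\|_2^2\,v_a\tag{4.8}$$
for $v,\tilde v\in V$ and $z\in Y$. In particular $QN(v)^s=0$.

Let $v\in\mathcal D$, $\|z\|_Y\le1$, $\|h\|_Y\le1$ and $u=v+z$. Then $|v|_n\le12e_n$ and $|z|_n,|h|_n\le e_n^2$. Lemma 4.3 (a) and (4.8) yield
$$|N(u)|_n'\le C\Gamma e_n^3,\qquad|(N(u)-N(v))^s|'_n\le C\Gamma e_n^{19/4},\tag{4.9}$$
$$|N(u,u,h)|_n'\le C\Gamma e_n^4,\qquad|N(u,u,h)^s|'_n\le C\Gamma e_n^{19/4}.\tag{4.10}$$
By (4.7), both $\Psi$ and its derivative are bounded by $C\Gamma\varepsilon^{1/8}\le1/2$ on the unit ball of $Y$. Thus $\Psi$ has a unique fixed point there. Estimate (4.6) follows from (4.8), (4.9) and $|f|'_{n(a)}\le\rho_a^6$.

The same computation bounds the derivative of $\Psi$ in $v$, so $z$ is Lipschitz in $v$. If $z'$ corresponds to $(\mu',v)$, then
$$z'-z=\Psi(z')-\Psi(z)+(\mu'-\mu)(A-\mu)^{-1}z'.$$
Let $\|\cdot\|_*$ be defined like $\|\cdot\|_Y$, with an additional factor $(1+n)^{-2}$. The sequences $(1+n)^2e_n^2$ and $(1+n)^2e_n^{11/4}$ are slowly varying. Hence the proof of (4.10) shows that $\Psi$ has Lipschitz constant $1/2$ for $\|\cdot\|_*$ as well. By Lemma 4.4 (ii), $\|(A-\mu)^{-1}z'\|_*\le\varepsilon^{-1/8}$. So $\|z'-z\|_*\le2\varepsilon^{-1/8}|\mu'-\mu|$. This norm controls the norm of $\mathcal W$, because $\sum_n(1+n)^2e_n^2<\infty$. $\square$

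The averaged map in (4.6) has degree zero on an annulus, so we exploit its sign through a maximum. Put
$$\varphi_\mu(v)=\tfrac12\langle u(\mu-A)u\rangle+\tfrac14\langle u^4\rangle-\tfrac34\langle u^2\rangle^2-\langle fu\rangle,\qquad u=u(\mu,v).$$
This is well defined, since $u$ is bounded and $Au\in L^2$.

**Lemma 4.6.** *If $v$ maximizes $\varphi_\mu$ on $\mathcal A$, then $u(\mu,v)$ solves (4.2). For all but countably many $\mu\in G(\mathcal K)$, the number $\langle u(\mu,v)^2\rangle$ is the same for all maximizers.*

*Proof.* Let $u=u(\mu,v)$ and $u'=u(\mu',v')$, and let $\Theta,\Theta'\in V$ be the corresponding residuals. The trapezoidal rule is exact for the quadratic terms and gives
$$\varphi_{\mu'}(v')-\varphi_\mu(v)=\tfrac12\langle(\Theta+\Theta')(v'-v)\rangle+\tfrac12(\mu'-\mu)\langle uu'\rangle+O(\|u'-u\|_\infty^2).\tag{4.11}$$
Hence $\nabla\varphi_\mu=\Theta(\mu,\cdot)$. By (4.5) and (4.6),
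$$\langle\Theta_av_a\rangle>0\quad\text{if }\|v_a\|_2=\rho_a,\qquad\langle\Theta_av_a\rangle<0\quad\text{if }\|v_a\|_2=3\rho_a.$$
So every maximizer is an interior point of $\mathcal A$, and $\Theta=0$ there.

Now let $v,v'$ be maximizers for $\mu<\mu'$. By (4.11) and Lemma 4.5,
$$0\le[\varphi_{\mu'}(v')-\varphi_\mu(v')]-[\varphi_{\mu'}(v)-\varphi_\mu(v)]\le\tfrac12(\mu'-\mu)\big(\langle u'^2\rangle-\langle u^2\rangle+C_{\mathcal K}(\mu'-\mu)\big).$$
Thus the intervals spanned by the values of $\langle u^2\rangle+C_{\mathcal K}\mu$ on the maximizers have disjoint interiors for distinct $\mu$. Only countably many of them can have positive length. $\square$

Fix $\mu\in G$ outside the exceptional sets of all configurations. If $\mu\in G(\mathcal K)$, let $m(\mathcal K)$ be the common value of $\langle u^2\rangle$ in Lemma 4.6. Choose a dyadic $\rho_*\le\rho_0$ such that Lemma 4.4 (iii) applies to every dyadic $\rho\le\rho_*$.

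**Lemma 4.7.** *Let $\mu\in G(\mathcal K)$ and let $\rho\le\rho_*$ be dyadic. One can add to $\mathcal K$ a pair $(a,\rho)$ so that the result $\mathcal K'$ is a configuration, $\mu\in G(\mathcal K')$, and*
$$\rho^2/2\le m(\mathcal K')-m(\mathcal K)\le200\rho^2.$$

*Proof.* Take distinct $a_1,a_2,\dots$ from Lemma 4.4 (iii). Then $n(a_i)\to\infty$. So for large $i$, adding $(a_i,\rho)$ gives a configuration $\mathcal K_i$ with $\mu\in G(\mathcal K_i)$, and each fixed $e_n$ is eventually unchanged. Denote the corresponding maps by $u_i(v,v')$ and $\varphi_i(v,v')$, where $v\in\mathcal D$, $v'\in V_{a_i}$ and $\|v'\|_2\le3\rho$.

Let $v_i\to v$ and let $v_i'$ be arbitrary. Every subsequence of $u_i(v_i,v_i')$ has a further subsequence that converges in $\ell^1$ on each shell. The limit has the form $v+z$ with $\|z\|_Y\le1$. By Lemma 4.3 (b) and the uniqueness in Lemma 4.5, it equals $u(\mu,v)$. Using Lemma 4.3 (b) again, we see that $\nabla_v\varphi_i(v,v')\to\nabla\varphi_\mu(v)$ uniformly.

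Now let $(v_i,v_i')$ be maximizers for $\mathcal K_i$, and pass to a subsequence with $v_i\to v$. Integrating along segments in $\mathcal D$, we find for every $\tilde v\in\mathcal A$ that
$$\varphi_\mu(\tilde v)-\varphi_\mu(v)=\lim_i\,[\varphi_i(\tilde v,v_i')-\varphi_i(v_i,v_i')]\le0.$$
Thus $v$ is a maximizer for $\mathcal K$.

For $n\le n(a_i)/2$ we have $|u_i|_n\le C_{\mathcal K}(1+n)^{-16}$. By dominated convergence, the contribution of these shells to $\langle u_i^2\rangle$ tends to $m(\mathcal K)$. The other shells contribute at least $\|v_i'\|_2^2\ge\rho^2$, and at most
$$169\rho^2\sum_{d\in\mathbb Z}(1+|d|)^{-32}+o(1)\le170\rho^2+o(1).$$
Take $\mathcal K'=\mathcal K_i$ with $i$ large. $\square$

*Proof of Theorem 4.1.* Start with the empty configuration $\mathcal K_0$, and put $\delta_s=(\mu-\alpha)/3-m(\mathcal K_s)$. Since $m(\mathcal K_0)\le C\varepsilon^2$, we have $\delta_0>0$ for large $\Lambda$.

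Given $\mathcal K_s$ with $\delta_s>0$, let $r_s$ be the largest dyadic number with $r_s\le\rho_*$ and $400r_s^2\le\delta_s$. Obtain $\mathcal K_{s+1}$ from Lemma 4.7 by adding a pair $(a_s,r_s)$. Then
$$\delta_s/2\le\delta_{s+1}\le\delta_s-r_s^2/2.$$
The equality $r_s=\rho_*$ can hold only finitely often, and otherwise $r_s^2>\delta_s/1600$. Hence $\delta_s\to0$ geometrically, and $\sum r_s<\infty$.

Let $u_s$ be a solution of (4.2) given by Lemma 4.6 for $\mathcal K_s$. Then
$$|u_s|_n\le13e_n^0+13\sum_{i\ge0}r_i(1+|n-n(a_i)|)^{-16}.$$
The right side is independent of $s$ and summable in $n$. So a subsequence converges in $\mathcal W$. Its limit satisfies (4.2), and it satisfies (4.3) because $\delta_s\to0$. Finally, $\|u\|_2^2=(\mu-\alpha)/3$, where $\mu\ge\Lambda-1$ and $\Lambda$ can be arbitrarily large. $\square$

## 5. Applications

We first check that the hypotheses on the period are typical.

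**Proposition 5.1.** *Conditions (A1)–(A3) hold for almost every $T>0$. Condition (A1) also holds whenever both sequences $(c_{2n})$ and $(c_{2n+1})$ are unbounded.*

*Proof.* Let $\psi:\mathbb N\to[0,1]$ be nonincreasing, with divergent sum. Schmidt's theorem [14] says that, for almost every real $\omega$, the number of integer pairs with $1\le l\le L$ and $0\le\omega l-j<\psi(l)$ is asymptotic to $\sum_{l\le L}\psi(l)$. Apply it to $\pm\omega$, with $\psi(l)=\min(1,c/l)$ and all rational $c>0$. When $l(\omega l-j)$ is bounded, $\lambda(j,l)=2\omega l(\omega l-j)+o(1)$. This gives (A2), and hence (A1).

The Gauss map is ergodic and $c_1^{3/4}$ is integrable for the Gauss measure (see [5, Chapter 3]). So Birkhoff's theorem gives (A3).

For the last statement, the numbers $\lambda(p_n,q_n)$ alternate in sign and have modulus at most $C/c_{n+1}$. They therefore approach zero from both sides, and the numbers $\lambda(ip_n,iq_n)=i^2\lambda(p_n,q_n)$ are dense. $\square$

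### The string with a cubic nonlinearity

Take $g(u)=\pm u^3$. Every weak solution then lies in $L^3$, so Theorem 3.2 (b) applies to it. A Hölder continuous $f$ satisfies $\sum|l|^{2s}|\widehat f(k)|^2<\infty$ for some $s>0$, and hence (4.1). Theorems 3.2 and 4.1 therefore answer both questions from the Introduction.

**Theorem 5.2.** *For almost every $T>0$, the periodic Dirichlet problem for*
$$u_{tt}-u_{xx}\pm u^3=f(x,t)$$
*has infinitely many continuous weak solutions for every Hölder continuous $f\in C_T$. It has no weak solution for any $f$ in a residual subset of $C_T$.*

By Theorem 3.2 (b), the nonexistence statement also holds for every polynomial $g$ of degree at least two, and for $g(u)=\pm|u|^{p-1}u$ with $p>2$. For these powers, the conclusion of Tanaka's theorem [15] fails for almost every period.

### The string with a bounded nonlinearity

Let $g(u)=\arctan u$. If $T=2\pi$, the Landesman–Lazer type condition $\|f\|_\infty<\pi/2$ guarantees a bounded weak solution [4]. Theorem 3.2 shows that no such criterion is available for a typical period.

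**Theorem 5.3.** *Assume (A1), and let $g\in C^2(\mathbb R)$ have a bounded second derivative, for instance $g(u)=\arctan u$ or $g(u)=\sin u$. Then every nonempty open subset of $C_T$ contains a force for which (1.1) has no weak solution in $L^2$.*

*Proof.* Apply Theorem 3.2 (b) with $p=2$. The set $\mathcal R$ is dense by Baire's theorem. $\square$
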